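# Arnold's mechanism is generic in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be a time-periodic Tonelli Lagrangian on a closed manifold of any dimension. We prove that, after adding a $C^r$-generic potential ($2\le r<\infty$), the Mañé set of *every* cohomology class contains only finitely many orbits outside the Aubry set, in every finite Galois cover. A weaker statement, sufficient for the applications, holds for $r=\infty$. Thus the finiteness hypothesis in Bernard's form of Arnold's mechanism holds generically for all classes at once. We deduce generic Arnold diffusion in a priori unstable systems whose inner dynamics is an arbitrary Tonelli system of arbitrary dimension, with no integrability or hyperbolicity assumption. We also obtain diffusion in all directions along a single resonance of a nearly integrable system.

## 1. Introduction

### 1.1 Setting

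Let $M$ be a closed connected Riemannian manifold of dimension $d$. Put $b=\dim H^1(M,\mathbb R)$, $\mathbb T=\mathbb R/\mathbb Z$ and $C^r=C^r(\mathbb T\times M)$. We identify $H^1(M,\mathbb R)$ with a vector space of smooth closed forms, with the sup norm.

A *Tonelli Lagrangian* is a $C^2$ function on $\mathbb T\times TM$ that is superlinear with positive definite Hessian in the velocity and has a complete flow. We fix one, $L$, and assume that $L+U$ is complete for every $U\in C^2$. This holds, for example, if the Hamiltonian satisfies $|\partial_tH|\le C(1+|H|)$. We write $\phi$ for the time-one map on $T^*M$ of the system under discussion.

We recall the forcing relation of Bernard [B]. A *pseudograph* of class $c$ is a set
$$\mathcal G_{c,u}=\{(x,c_x+du_x): du_x\text{ exists}\}$$
with $u$ semiconcave. The class $c$ *forces* $c'$ if there is an $N$ such that every pseudograph $\mathcal G$ of class $c$ admits a pseudograph $\mathcal G'$ of class $c'$ with $\overline{\mathcal G'}\subset\bigcup_{i=1}^N\phi^i(\mathcal G)$. Mutual forcing is an equivalence relation, whose classes are the *forcing classes*.

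By [B, 0.10], within one forcing class any two Lagrangian graphs are joined by an orbit, any two Aubry sets are joined by a heteroclinic orbit, and neighbourhoods of Mather sets can be visited in any order.

We denote the Aubry and Mañé sets by $\tilde{\mathcal A}\subset\tilde{\mathcal N}$ and their projections by $\mathcal A\subset\mathcal N$. A *cover* means a finite connected Galois cover $P:\hat M\to M$, possibly trivial.

### 1.2 Previous results

Bernard [B, Theorem 0.12] proved that $c$ is interior to its forcing class if there are finitely many static classes and $\tilde{\mathcal N}\setminus\tilde{\mathcal A}$ is a nonempty finite union of orbits. He deduced diffusion along a two-dimensional invariant cylinder under two nondegeneracy hypotheses [B, 0.4 and §11]. He left open the genericity of the hypothesis on minimizing homoclinic orbits. The difficulty is that it is needed for uncountably many classes simultaneously.

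The best results I know are the following.

- Bernard and Contreras [BC] proved, in any dimension, that generically every $c$ has finitely many static classes. This gives no control of $\tilde{\mathcal N}\setminus\tilde{\mathcal A}$.
- Cheng and Yan [CY1, CY2] proved generic total disconnectedness of the minimizing homoclinics to invariant circles in a *two-dimensional* normally hyperbolic cylinder. They use the ordering of the circles to parametrize the barrier functions in a Hölder way. This argument underlies the a priori stable results of Bernard–Kaloshin–Zhang [BKZ], Kaloshin–Zhang [KZ] and Cheng–Xue [CX], which reduce to twist maps or to subsystems with two degrees of freedom. Cheng and Xue ask, among other things, for a proof not relying on the Aubry–Mather theory of twist maps.
- For cylinders of higher dimension, a case described as widely open in [B2], there are now perturbative results. Davletshin and Treschev [DT] obtain generic diffusion along arbitrary curves, with speed estimates, for $H_0+\varepsilon H_1$. There $H_0$ is integrable with one hyperbolic degree of freedom, and $\varepsilon<\varepsilon_0(H_0,H_1)$. See also [DLS, GLS], and [CL, DZ] for analytic genericity. These works use a normally hyperbolic manifold and Melnikov theory or assumed transversality.

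### 1.3 New results

**Theorem 1.** *Let $2\le r\le\infty$. There is a residual set $\mathcal R^r\subset C^r$ with the following property. For every $U\in\mathcal R^r$, every $c\in H^1(M,\mathbb R)$ and every cover $P$ with $k$ sheets, the lift of $L+U$ at the class $P^*c$ satisfies:*

1. *there are at most $k(2b+1)$ static classes;*
2. *$\mathcal N\setminus\mathcal A$ is totally disconnected;*
3. *if $r<\infty$, then $\tilde{\mathcal N}\setminus\tilde{\mathcal A}$ consists of at most $C(d,b,r)\,k^3$ orbits.*

Item 1 is essentially known from [BC], with a better bound. Items 2 and 3 are the main result. The proof also shows that, for $r<\infty$ and a dense set of $U\in C^r$, the Mañé potential is locally Hölder in $c$, in any dimension (Proposition 9).

The next theorem contains [B, Theorem 0.12]. Its proof follows the scheme of [B, §9]. Related variants appear in [BKZ, KZ].

**Theorem 2.** *Suppose that a Tonelli Lagrangian $L$ has, at the class $c_0$, finitely many and at least two static classes, and that $\mathcal N\setminus\mathcal A$ is totally disconnected. Then there is $\epsilon>0$ such that, for every Tonelli Lagrangian $L'$ with $\sup|L'-L|<\epsilon$, the ball $\{|c-c_0|<\epsilon\}$ lies in one forcing class of $L'$.*

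Call a class $c$ *split* if, in some cover, $P^*c$ has at least two static classes.

**Theorem 3.** *Let $2\le r\le\infty$.*

1. *For $U\in\mathcal R^r$, every split class of $L+U$ is interior to its forcing class. Hence every connected set of split classes lies in one forcing class.*
2. *Let $\mathcal U\subset C^r$ be open, and let $\Gamma$ be a compact connected set of classes that are split for all $U\in\mathcal U$. Then $\Gamma$ lies in one forcing class for all $U$ in a subset of $\mathcal U$ that is $C^r$-dense and relatively $C^0$-open.*

By [B, 7.2], this gives a dichotomy for generic $U$. Either $c$ is interior to its forcing class, or every neighbourhood in $\mathbb T\times M$ of its suspended Aubry set carries all of $H_1(M,\mathbb Z)$. Some exception of this kind is necessary, since KAM tori persist and the class of an invariant Lagrangian graph is alone in its forcing class [B, 5.2].

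**Corollary 4 (a priori unstable systems).** *Let $M=M_1\times M_2$ with $H_1(M_2,\mathbb Z)\ne0$, and let $o\in M_2$. Suppose*
$$L=L_1(t,q_1,v_1)+\tfrac12|v_2|^2+V(t,q_1,q_2),$$
*where $L_1$ is Tonelli and $V\ge0$ is $C^2$ and vanishes exactly on $\{q_2=o\}$. There is $\epsilon_0>0$, independent of $L_1$, such that the following hold for $2\le r\le\infty$ and $\mathcal U=\{U\in C^r:\|U\|_{C^0}<\epsilon_0\}$.*

- *For a residual set of $U\in\mathcal U$, the whole space $H^1(M_1,\mathbb R)$ lies in one forcing class of $L+U$.*
- *Any given bounded subset of $H^1(M_1,\mathbb R)$ lies in one forcing class for an open dense set of $U\in\mathcal U$.*

For $M_1=\mathbb T^n$ and generic $U$, any $I,I'\in\mathbb R^n$ are therefore joined by an orbit with $p_1(0)=I$ and $p_1(t)=I'$. For $n=1$ this is the conclusion of [B, 0.4], obtained there for $U=0$ under his two hypotheses. Here $n$ is arbitrary, $L_1$ may be far from integrable, the coupling may be large, and $V$ may be flat along its zero set.

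**Corollary 5 (a single resonance).** *Let $M=\mathbb T^{d-1}\times\mathbb T\ni(\theta,y)$ with $d\ge2$, and let $2\le r\le\infty$. Let $H_0(p)$ be $C^2$ with $D^{-1}\le\partial^2H_0\le D$, and write $\nabla H_0=\omega=(\omega',\omega_d)$. Suppose that the average $\bar V(y)$ of $V_0\in C^r$ over $(t,\theta)$ has a unique minimum point.*

*Then there are $\delta>0$ and a finite set $\mathcal K\subset\mathbb Z^d\setminus\{0\}$ with the following property. Let $\Gamma$ be a compact connected subset of*
$$\{p:\ \omega_d(p)=0,\quad \nu\cdot(1,\omega'(p))\neq0\text{ for all }\nu\in\mathcal K\}.$$
*For every sufficiently small $\mu>0$, and an open dense set of $V$ in $\{V\in C^r:\|V-V_0\|_{C^0}<\delta\}$, the set $\Gamma$ lies in one forcing class of $H_0-\mu V$.*

In [BKZ] the drift follows a curve defined by $d-1$ resonances. Here one resonance suffices, and $\Gamma$ may have dimension $d-1$.

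We do not obtain time estimates, analytic genericity, or passage through strong double resonances. Genericity always refers to all potentials, not to those preserving a given cylinder.

### 1.4 Method

We add a random potential made of independent bumps at all scales. A first use of an isolation lemma shows that, for every $c$, all minimizers of length $\epsilon^{-\lambda}$ pass within $O(\epsilon)$ of a set of bounded cardinality. Erasing loops then approximates the Mañé potential within $O(\epsilon)$ by curves of length $O(\epsilon^{-\lambda})$. This replaces the Hölder parametrization of Cheng and Yan.

At precision $\epsilon$, only polynomially many variational problems remain. A second use of the isolation lemma handles all of them.

The isolation lemma is a quantitative form of the convexity argument of Mañé [Ma] and Bernard–Contreras [BC], in the spirit of Mulmuley–Vazirani–Vazirani [MVV]. Its proof uses Minty's change of variables [Mi].

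## 2. Background

In §§2–5 we fix a cover $P:\hat M\to M$ with $k$ sheets. The metric, $L$, $U$ and $c$ are pulled back from $M$, and all variational objects live on $\hat M$. Put $m=2b+1$.

For an integer $n\ge1$, let $A^n(x,y)$ be the least action of $L+U-c$ among curves $[0,n]\to\hat M$ from $x$ to $y$. A curve realizing it is a *minimizer*. Let $\alpha=-\lim A^n/n$, and put
$$B^n=A^n+n\alpha,\qquad \Phi^T=\min_{1\le n\le T}B^n,\qquad \Phi=\inf_{n\ge1}B^n,\qquad h=\liminf_{n\to\infty}B^n.$$
Thus $\Phi$ is the Mañé potential and $h$ is the Peierls barrier. Put also
$$\Delta(x,y,z)=\Phi(x,y)+\Phi(y,z)-\Phi(x,z),\qquad Z(x,z)=\{y:\Delta(x,y,z)=0\}.$$
A curve is *calibrated* by $u$ if, between any two integer times, the increment of $u$ equals the action of $L+U-c+\alpha$. We use the following standard facts.

**(F1)** [B, 1.3, 1.4, 3.1, Appendix B]. For $(c,U)$ in a compact subset of $H^1(M,\mathbb R)\times C^2$ there is $K\ge1$ such that minimizers have speed at most $K$, all $B^n$ are $K$-Lipschitz in each variable, $|B^n|\le K$, and $|\alpha|\le K$. Consequently $A^n/n$ and $\alpha$ vary by at most $K|c-c'|+\|U-U'\|_{C^0}$. Limits of minimizers, along converging parameters, are minimizers.

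**(F2)** [B, 3.8, 3.11, 4.1, 4.2]. Both $\Phi$ and $h$ satisfy the triangle inequality, and $\Phi(x,x)\ge0$. We have $\mathcal A=\{h(x,x)=0\}=\{\Phi(x,x)=0\}$, and $\Phi(x,y)=h(x,y)$ if $x$ or $y$ is in $\mathcal A$. The static class of $a\in\mathcal A$ is $S(a)=\{x:h(a,x)+h(x,a)=0\}$. It is the projection of a compact invariant set of minimizing orbits.

**(F3)** [B, 3.3, 3.7–3.9]. The weak KAM solutions are the fixed points of $u\mapsto\min_y(u(y)+B^1(y,\cdot))$. They form a compact set modulo constants, include the functions $h(y,\cdot)$, and are stable under finite-valued infima. Each satisfies
$$u(x)=\min_y\,(u(y)+h(y,x))=\min_{a\in\mathcal A}\,(u(a)+h(a,x)).$$

**(F4)** [B, 3.5, 3.6, 3.10, 4.3, 4.7]. The set $\mathcal N$ is compact. If $h(x,y)+h(y,z)=h(x,z)$, then $y\in\mathcal N$. Every orbit of $\tilde{\mathcal N}\setminus\tilde{\mathcal A}$ is heteroclinic between two different static classes, and its projection misses $\mathcal A$. Those going from $S(a)$ to $S(a')$ lie in a single graph over $Z(a,a')$, and are calibrated by $h(a,\cdot)$ and by $-h(\cdot,a')$.

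**(F5)** [B, 4.5, 4.6]; see also [CP]. If $S(a)\ne S(a')$, every neighbourhood of $S(a)$ meets $Z(a,a')\setminus S(a)$. The invariant set above a static class is not a disjoint union of two nonempty compact invariant sets.

## 3. Three lemmas

Let $\mathcal C$ be a set, with maps $F:\mathcal C\to\mathbb R$ and $w:\mathcal C\to\mathbb R^n$. Given $\xi\in\mathbb R^n$, call $\gamma\in\mathcal C$ *$\delta$-optimal* if its cost $F(\gamma)+\xi\cdot w(\gamma)$ is within $\delta$ of the infimum. An *$(\eta,\delta)$-flag* is a sequence $\gamma_1,\dots,\gamma_{n+1}$ of $\delta$-optimal elements such that
$$w(\gamma_i)\in[0,1]^n,\qquad w_l(\gamma_i)=0\ \ (l<i),\qquad w_i(\gamma_i)\ge\eta\ \ (i\le n).$$

**Lemma 6 (isolation).** *Let $\xi$ be uniform in $[0,\sigma]^n$, with $0<\sigma\le1$. The outer probability that an $(\eta,\delta)$-flag exists is at most*
$$n!\,\big(2\sqrt{2\delta}/(\sigma\eta)\big)^n.$$

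*Proof.* Consider the pairs $(\xi,p)$ with $\xi\in[0,\sigma]^n$ and $p$ in the convex hull of those $w(\gamma)\in[0,1]^n$ for which $\gamma$ is $\delta$-optimal at $\xi$. Let $G$ be the closure of this set of pairs.

If $\gamma$ and $\gamma'$ are $\delta$-optimal at $\xi$ and $\xi'$, adding the two optimality inequalities gives $(\xi-\xi')\cdot(w(\gamma)-w(\gamma'))\le2\delta$. Hence
$$(\xi-\xi')\cdot(p-p')\le2\delta\qquad\text{for }(\xi,p),(\xi',p')\in G.$$
In particular $p-\xi=p'-\xi'$ implies $|\xi-\xi'|\le\sqrt{2\delta}$. The map $(\xi,p)\mapsto(\xi,p-\xi)$ preserves volume, and $p-\xi\in[-1,1]^n$ on $G$. So $\operatorname{vol}G\le(2\sqrt{2\delta})^n$.

If a flag exists at $\xi$, the slice of $G$ over $\xi$ contains the simplex with vertices $w(\gamma_i)$. One vertex is $0$, and the others form a triangular matrix with diagonal entries at least $\eta$. So the slice has volume at least $\eta^n/n!$. Markov's inequality finishes the proof. ∎

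Say that $(c,U)$ satisfies $\mathrm{Hit}(\rho,T)$ if there is $Y\subset\hat M$, with at most $km$ points, such that every minimizer $\gamma:[0,T]\to\hat M$ has $\operatorname{dist}(\gamma(l),Y)<\rho$ at some integer time $l$.

**Lemma 7 (loop erasure).** *$\mathrm{Hit}(\rho,T)$ implies $\Phi\le\Phi^{T'}\le\Phi+4Kkm\rho$, where $T'=(km+1)(T+1)$.*

*Proof.* Let $\gamma$ realize $B^n(x,y)$. Mark an integer $l\in[1,n-1]$ by $p\in Y$ if $\operatorname{dist}(\gamma(l),p)<\rho$. Any $T+1$ consecutive integers in $[1,n-1]$ include a marked one.

Let $l_1$ be the first marked integer, choose one of its marks, and let $l_1'$ be the last integer with that mark. Let $l_2$ be the first marked integer after $l_1'$, and continue. No mark is chosen twice, so there are at most $km$ steps.

Delete the intervals $[l_i,l_i']$. At most $km+1$ arcs remain, each of length between $1$ and $T+1$. The endpoints of a deleted arc are within $2\rho$ of each other. Since $B^l(z,z)\ge0$, that arc contributed at least $-2K\rho$ to $B^n(x,y)$. Moving the start of the next arc from $\gamma(l_i')$ to $\gamma(l_i)$ costs at most $2K\rho$. Hence $\Phi^{T'}(x,y)\le B^n(x,y)+4Kkm\rho$. ∎

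For $\kappa>0$, an *$(s,\kappa)$-fan* consists of points $a,a'\in\mathcal A$ and $x_1,\dots,x_{s+1}\in Z(a,a')$ such that $\Phi(x_i,x_i)\ge\kappa$ for all $i$ and, whenever $l<i$ and $Py=Px_l$,
$$\operatorname{dist}(y,x_i)\ge\kappa,\qquad\Delta(a,y,x_i)\ge\kappa,\qquad\Delta(x_i,y,a')\ge\kappa.\tag{1}$$

**Lemma 8.** *If more than $ks$ orbits of $\tilde{\mathcal N}\setminus\tilde{\mathcal A}$ go from $S(a)$ to $S(a')$, then there is an $(s,\kappa)$-fan for some $\kappa>0$.*

*Proof.* Let $O=\gamma(\mathbb Z)$ be the projection of such an orbit, and let $x=\gamma(0)$. We first show that
$$Z(a,x)\cup Z(x,a')\subset\mathcal A\cup O.\tag{2}$$

Put $u=\Phi(a,\cdot)$ and let $y\in Z(a,x)$, so that $u(x)-u(y)=\Phi(y,x)$. Take minimizers $\gamma_i:[-n_i,0]\to\hat M$ from $y$ to $x$ with $B^{n_i}(y,x)\to\Phi(y,x)$. We may assume that $n_i$ is constant or tends to infinity, and that $\gamma_i$ converges locally uniformly.

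On each integer subinterval, the normalized action of $\gamma_i$ minus the increment of $u$ is nonnegative. These defects are additive and their total tends to $0$. So the limit curve is calibrated by $u$. Its concatenation with $\gamma|_{[0,1]}$ is calibrated, hence minimizing, hence a solution of the Euler–Lagrange equation. The limit curve therefore coincides with $\gamma$.

If $n_i$ is constant, this gives $y\in O$. Otherwise it gives $\Phi(y,\gamma(-l))\le u(\gamma(-l))-u(y)$ for all $l\ge1$. At a limit point $z\in S(a)$ of $\gamma(-l)$ we get $\Phi(a,y)+\Phi(y,z)\le\Phi(a,z)$. Thus
$$\Phi(y,y)\le\Phi(y,z)+\Phi(z,a)+\Phi(a,y)\le\Phi(a,z)+\Phi(z,a)=0,$$
so $y\in\mathcal A$. The argument for $Z(x,a')$ is the same with time reversed. This proves (2).

By (F4), the projections of our orbits are pairwise disjoint. Choose $x_1$ on one of them, and discard the at most $k$ orbits whose projections meet the fibre $P^{-1}(Px_1)$. Choose $x_2$ on a remaining one, and continue up to $x_{s+1}$.

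For $l<i$, the fibre of $x_l$ misses the projected orbit of $x_i$. It also misses $\mathcal A$, which is invariant under deck transformations. By (2), the finitely many quantities in the definition of a fan are all positive. ∎

## 4. Random potentials

Fix an integer $r\ge2$, a potential $U_0\in C^r$ and a large integer $j_0$. For $j\ge j_0$ put $\epsilon_j=2^{-j}$, and choose an $\epsilon_j$-dense set $Y_j\subset M$ with $|Y_j|\le C\epsilon_j^{-d}$.

For $p\in Y_j$ choose a smooth function $\psi_{j,p}:\mathbb T\times M\to[0,1]$ such that:

- $\psi_{j,p}=1$ where $|t|\le2\epsilon_j$ and $\operatorname{dist}(x,p)\le2\epsilon_j$;
- $\psi_{j,p}=0$ unless $|t|<3\epsilon_j$ and $\operatorname{dist}(x,p)<3\epsilon_j$;
- $\|\psi_{j,p}\|_{C^r}\le C\epsilon_j^{-r}$.

Let the variables $\xi_{j,p}$ be independent and uniform in $[0,\epsilon_j^{r+d+1}]$, and put
$$U_\xi=U_0+\sum_{j\ge j_0}\sum_{p\in Y_j}\xi_{j,p}\psi_{j,p}.$$
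The potentials $U_\xi$ form a compact subset of $C^r$, within distance $C2^{-j_0}$ of $U_0$.

Fix an integer $R$. Let $K$ be the constant of (F1) for all $|c|\le R$ and all $\xi$; it is not random. Since there are countably many $R$, almost sure statements proved for each $R$ hold for all of them together.

For a $K$-Lipschitz curve $\gamma:[0,n]\to\hat M$, put $w_{j,p}(\gamma)=\int_0^n\psi_{j,p}(t,P\gamma(t))\,dt$. Counting integer times $l$, we have
$$\frac{\epsilon_j}{K}\,\#\{l<n:\operatorname{dist}(P\gamma(l),p)\le\epsilon_j\}\ \le\ w_{j,p}(\gamma)\ \le\ 6\epsilon_j\,\#\{l\le n:\operatorname{dist}(P\gamma(l),p)<6K\epsilon_j\}.\tag{3}$$

We shall apply Lemma 6 to finitely many of the $\xi_{j,p}$, conditionally on all the others. The set $\mathcal C$ will be a nonrandom compact set of $K$-Lipschitz curves of bounded duration. The action is lower semicontinuous on $\mathcal C$, and continuous in $\xi$ uniformly on $\mathcal C$. The existence of a flag is therefore a closed condition on $\xi$, and Fubini's theorem applies.

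Put
$$\lambda=2m(r+3d+2)+2,\qquad T_j=(km+1)(\epsilon_j^{-\lambda}+1).$$

**Proposition 9.** *Almost surely, for all large $j$ and all $|c|\le R$, the pair $(c,U_\xi)$ satisfies $\mathrm{Hit}(6K\epsilon_j,\epsilon_j^{-\lambda})$. Consequently*
$$\Phi\le\Phi^{T_j}\le\Phi+24K^2km\,\epsilon_j,\tag{4}$$
*and $c\mapsto\Phi\in C(\hat M\times\hat M)$ is Hölder on $\{|c|\le R\}$ with exponent $1/(\lambda+1)$.*

*Proof.* Write $\epsilon=\epsilon_j$ and $T=\epsilon^{-\lambda}$. Fix a $1/T$-net in $\{|c|\le R\}$ with at most $CT^b$ points. Let $\mathcal C$ be the set of all $K$-Lipschitz curves $[0,T]\to\hat M$. The cost of a curve at $c$ is its action for $L+U_\xi-c$, divided by $T$.

Suppose that $\mathrm{Hit}(6K\epsilon,T)$ fails at some $c$. We choose minimizers $\gamma_1,\dots,\gamma_{m+1}$ and points $p_1,\dots,p_m\in Y_j$ inductively. Take $\gamma_i$ to stay at distance at least $6K\epsilon$ from $P^{-1}\{p_1,\dots,p_{i-1}\}$ at all integer times. Then, by the pigeonhole principle, take $p_i$ within $\epsilon$ of $P\gamma_i(l)$ for at least $T/|Y_j|$ integers $l<T$. By (3),
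$$w_{j,p_l}(\gamma_i)=0\quad(l<i),\qquad w_{j,p_i}(\gamma_i)/T\ge\eta:=\frac{\epsilon}{K|Y_j|}\ge\epsilon^{d+1}/C.$$
In particular the $p_i$ are distinct. Also $w_{j,p}/T\in[0,1]$ for every curve.

By (F1), each $\gamma_i$ has cost at most $-\alpha+K/T$ at $c$, while every curve has cost at least $-\alpha-K/T$. Replacing $c$ by a nearest net point changes each cost by at most $K/T$. So, at that net point, the $\gamma_i$ form an $(\eta,4K/T)$-flag for the variables $\xi_{j,p_1},\dots,\xi_{j,p_m}$, with $w_l=w_{j,p_l}/T$.

Apply Lemma 6, and sum over the net points and the tuples $(p_1,\dots,p_m)$. The probability of failure at scale $j$ is at most
$$C\,T^b\,\epsilon^{-dm}\big(T^{-1/2}\epsilon^{-(r+2d+2)}\big)^m=C\,T^{-1/2}\epsilon^{-m(r+3d+2)}=C\epsilon .$$
The Borel–Cantelli lemma gives the first assertion, and Lemma 7 gives (4).

Finally, (4) and (F1) give $\|\Phi_c-\Phi_{c'}\|_\infty\le C\epsilon_j+C\epsilon_j^{-\lambda}|c-c'|$ for all large $j$. Take $\epsilon_j$ comparable to $|c-c'|^{1/(\lambda+1)}$. ∎

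Put
$$s=2(\lambda+1)(b+1)+4d+2 .$$

**Proposition 10.** *Almost surely, $L+U_\xi$ has no $(s,\kappa)$-fan for any $|c|\le R$ and any $\kappa>0$.*

*Proof. Step 1: excluding flags.* Fix a level $J$ and distinct points $p_1,\dots,p_s\in Y_J$. Let $j$ be large and write $\epsilon=\epsilon_j$. Choose an $\epsilon/T_j$-net in $\{|c|\le R\}$, an $\epsilon/T_j$-net in $[-K,K]$, and an $\epsilon$-net in $\hat M$.

To net points $\bar c$, $\beta$, $z$, $z'$ associate the following *test problem*. The set $\mathcal C$ consists of the $K$-Lipschitz curves $[0,n]\to\hat M$, with $1\le n\le T_j$, that start within $\epsilon$ of $z$ and end within $\epsilon$ of $z'$. The cost is the action of $L+U_\xi-\bar c+\beta$. The parameter $\beta$ stands in for the random number $\alpha$, so that the cost is affine in $\xi$.

There are at most $C\epsilon^{-(\lambda+1)(b+1)-2d}$ test problems. Apply Lemma 6 to the variables $\xi_{J,p_1},\dots,\xi_{J,p_s}$, with
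$$w_l=w_{J,p_l},\qquad\eta=\epsilon_J/K,\qquad\delta=56K^2km\,\epsilon .$$
Here $\sigma$ and $\eta$ do not depend on $j$. Each test problem has a flag with probability at most $C_J\epsilon^{s/2}$. So the probability that some test problem at scale $j$ has one is at most $C_J\epsilon$.

By Borel–Cantelli and countability, the following holds almost surely: for every $J$ and every tuple $(p_l)$, no test problem at scale $j$ has such a flag once $j$ is large. Fix $\xi$ with this property for which Proposition 9 also holds.

*Step 2: a fan gives flags at all small scales.* Suppose that $a,a',x_1,\dots,x_{s+1}$ is an $(s,\kappa)$-fan at $c$. Choose $J$ such that
$$\rho:=7K\epsilon_J<\kappa/(8K),\qquad 6k\epsilon_J\le1 .$$
For $l\le s$, choose $p_l\in Y_J$ within $\epsilon_J$ of $Px_l$.

Let $j$ be so large that (4) holds and $\theta:=24K^2km\,\epsilon_j<\kappa/4$. Let $\gamma_i$ be the concatenation of minimizers realizing $\Phi^{T_j}(a,x_i)$ and $\Phi^{T_j}(x_i,a')$. Its duration is at most $2T_j$. Step 1 holds verbatim with $2T_j$ in place of $T_j$, and we take the test problems, and the almost sure event, in that form. The action of $\gamma_i$ for $L+U_\xi-c+\alpha$ is at most
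$$\Phi(a,a')+2\theta.\tag{5}$$
We check the four conditions for a flag.

*(i) Diagonal entries.* The curve $\gamma_i$ passes through $x_i$ at an interior integer time. By (3), $w_{J,p_i}(\gamma_i)\ge\epsilon_J/K$ for $i\le s$.

*(ii) Zero entries.* Let $x$ be the position of $\gamma_i$ at an integer time. Then $x=x_i$, or $\Delta(a,x,x_i)\le\theta$, or $\Delta(x_i,x,a')\le\theta$. The function $\Delta$ is $2K$-Lipschitz in its middle variable. By (1), $x$ is at distance more than $\rho$ from the fibre of $x_l$ for each $l<i$. By (3), $w_{J,p_l}(\gamma_i)=0$. Together with (i), this shows that the $p_l$ are distinct.

*(iii) Upper bound.* Let $y$ lie in the fibre of any $x_l$. Then $\Phi(y,y)\ge\kappa$, by invariance under deck transformations. If $\gamma_i$ were within $\rho$ of $y$ at two integer times, its action would be at least
$$\Phi(a,y)+\Phi(y,y)+\Phi(y,a')-4K\rho>\Phi(a,a')+\kappa/2,$$
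contradicting (5). So (3) gives $w_{J,p_l}(\gamma_i)\le6k\epsilon_J\le1$.

*(iv) Optimality.* Take the test problem whose parameters are nearest to $c,\alpha,a,a'$. Its set $\mathcal C$ contains the $\gamma_i$. Every curve in $\mathcal C$ has action at least $\Phi(a,a')-4K\epsilon_j$ for $L+U_\xi-c+\alpha$. Passing to the net parameters changes each action by at most $(K+1)\epsilon_j$. By (5), the $\gamma_i$ are optimal up to $2\theta+(6K+2)\epsilon_j\le56K^2km\,\epsilon_j$.

Thus a flag exists for every large $j$, with $J$ and $(p_l)$ fixed. This contradicts Step 1. ∎

## 5. Proof of Theorem 1

Since $\pi_1(M)$ is finitely generated, there are countably many covers up to isomorphism. It suffices to treat the fixed cover $P$.

**Continuity.** For positive integers $R,n,T$, the set of $U\in C^2$ such that $\mathrm{Hit}(1/n,T)$ holds for all $|c|\le R$ is open. Indeed, suppose the property fails at $(c_i,U_i)\to(c,U)$. For any $Y$ with at most $km$ points, there are minimizers for $(c_i,U_i)$ that stay at distance at least $1/n$ from $Y$ at integer times. A limit is such a minimizer for $(c,U)$.

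Let $\mathcal O_{R,n}$ be the union of these open sets over $T$, and let $\mathcal R_0=\bigcap_{R,n}\mathcal O_{R,n}$. Every $U\in\mathcal R_0$ has the following two properties.

- *Each $c$ has at most $km$ static classes.* Every static class carries a minimizing orbit, so it comes within $1/n$ of the set $Y$. For large $n$ this is impossible for $km+1$ disjoint compact sets.
- *If $(c_i,U_i)\to(c,U)$ in $H^1\times C^2$, then $\Phi_{c_i,U_i}\to\Phi_{c,U}$ uniformly.* By openness and Lemma 7, for each $n$ there is one $T'$ such that $\Phi^{T'}$ is within $4Kkm/n$ of $\Phi$, both at $(c,U)$ and at $(c_i,U_i)$ for large $i$. By (F1), $\Phi^{T'}$ is continuous in the parameters.

**Two exceptional sets.** Let $\mathcal F_{R,n}$ be the set of $U\in C^2$ having an $(s,1/n)$-fan for some $|c|\le R$. Let $\mathcal Q_{R,n}$ be the set of $U\in C^2$ such that, for some $|c|\le R$ and $a,a'\in\mathcal A$, the compact set
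$$Z(a,a')\cap\{x:\Phi(x,x)\ge1/n\}\tag{6}$$
contains a continuum of diameter at least $1/n$.

Both sets are defined by closed conditions on $\Phi$ and on data in compact spaces. For $\mathcal Q_{R,n}$, recall that a Hausdorff limit of continua is a continuum. By the continuity just proved, a point of $\mathcal R_0$ in the $C^2$-closure of either set belongs to that set.

**Finite $r$.** Suppose that $U\in\mathcal R_0$ lies in no $\mathcal F_{R,n}$. By Lemma 8 and (F4), for each $c$ the set $\tilde{\mathcal N}\setminus\tilde{\mathcal A}$ has at most $ks(km)^2$ orbits. Then $\mathcal N\setminus\mathcal A$ is countable. So $U$ satisfies items 1–3 and lies in no $\mathcal Q_{R,n}$.

By Propositions 9 and 10, almost every $U_\xi$ is such a potential. Since $U_0$ and $j_0$ are arbitrary, these potentials are dense in $C^r$. Therefore each of the $C^2$-open sets
$$\mathcal O_{R,n},\qquad C^2\setminus\overline{\mathcal F_{R,n}},\qquad C^2\setminus\overline{\mathcal Q_{R,n}}$$
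meets $C^r$ in an open dense set. Let $\mathcal R^r$ be their intersection in $C^r$.

**The case $r=\infty$.** The sets $\mathcal O_{R,n}$ and $C^2\setminus\overline{\mathcal Q_{R,n}}$ do not depend on $r$. They are $C^2$-open and dense in every $C^r$ with $r$ finite. By smoothing, they meet $C^\infty$ in open dense sets. Let $\mathcal R^\infty$ be their intersection in $C^\infty$.

For $U\in\mathcal R^\infty$, item 1 holds, and the compact sets (6) are totally disconnected, hence of dimension at most zero. By (F4), $\mathcal N\setminus\mathcal A$ is a countable union of them, with $a,a'$ running over representatives of the static classes. The countable sum theorem [HW, Chapter II] says that a separable metric space which is a countable union of closed zero-dimensional subsets is zero-dimensional. This gives item 2. ∎

## 6. Forcing

In this section the notation of §2 refers to $L$ and $c_0$ on $M$, under the hypotheses of Theorem 2. We begin with two observations.

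**(A)** *Every point outside $\mathcal A$, and every static class, has arbitrarily small open neighbourhoods whose boundaries miss $\mathcal N$.*

This is clear for points outside $\mathcal N$. For $x\in\mathcal N\setminus\mathcal A$, take a small closed ball around $x$ that misses $\mathcal A$. Its intersection with $\mathcal N$ is compact and totally disconnected. So $x$ has a relatively clopen neighbourhood in this intersection that lies in the interior of the ball. A thin open neighbourhood of that set works.

For a static class $S$, take a small open set $\Omega\supset S$ whose closure misses the other classes. Cover $\partial\Omega$ by finitely many small sets of the kind just constructed, and add them to $\Omega$.

**(B)** Fix one representative in each static class. Given a weak KAM solution $u$, write $a\preceq_ua'$ if $u(a')=u(a)+h(a,a')$. By (F2) and (F3), this is a partial order on the representatives. *If $a$ is minimal, then $u=u(a)+h(a,\cdot)$ near $S(a)$* (compare [B, 9.6]).

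Indeed, on $S(a)$ this identity holds for every solution. For $x\in S(a)$ and a representative $a'\ne a$, minimality gives
$$u(a')+h(a',x)=u(a')+h(a',a)+h(a,x)>u(a)+h(a,x).$$
The strict inequality between the outer terms persists near $S(a)$. The claim follows from (F3), where the minimum may be taken over the representatives.

**Lemma 11.** *For every weak KAM solution $u_0$ there are nonempty open sets $W_1,W_2$, with $\overline{W_1}$ in a coordinate ball, such that for every $x\in M$ all minimum points of*
$$(y,z)\mapsto u_0(y)+h(y,z)+h(z,x)\tag{7}$$
*on $\overline{W_1}\times\overline{W_2}$ lie in $W_1\times W_2$.*

*Proof.* Let $a$ be minimal for $u_0$, and normalize $u_0(a)=0$. Let $a'$ be another representative. By (F5), (A) and (B), we can choose a small open set $W_1$ that meets $Z(a,a')$, with $\partial W_1\cap\mathcal N=\emptyset$ and $u_0=h(a,\cdot)$ on $\overline{W_1}$. Put
$$u_1(z)=\min_{y\in\overline{W_1}}\big(h(a,y)+h(y,z)\big).\tag{8}$$
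This is a weak KAM solution. It satisfies $u_1\ge h(a,\cdot)$, with equality at $a'$.

Choose $a''\preceq_{u_1}a'$ minimal for $u_1$. Then
$$u_1(a'')=h(a,a')-h(a'',a')\le h(a,a'').$$
So $u_1=h(a,\cdot)$ at $a''$, and hence on $S(a'')$. For $z\in S(a'')$, every minimum point in (8) lies in $\mathcal N$ by (F4), and therefore in $W_1$. By compactness, all minimum points still lie in $W_1$ for $z$ near $S(a'')$.

By (A) and (B), choose an open set $W_2\supset S(a'')$ with $\partial W_2\cap\mathcal N=\emptyset$, such that on $\overline{W_2}$ this last property holds and $u_1=u_1(a'')+h(a'',\cdot)$.

Let $(y,z)$ minimize (7). Then $y$ realizes (8), so $y\in W_1$. Also $z$ minimizes $h(a'',z)+h(z,x)$ on $\overline{W_2}$. This minimum equals $h(a'',x)$, the value at $z=a''$. So $z\in\mathcal N$ by (F4), and hence $z\in W_2$. ∎

### Proof of Theorem 2

By compactness there is $\theta>0$ such that, for all $x$, the function (7) exceeds its minimum by at least $\theta$ on $(\overline{W_1}\times\overline{W_2})\setminus(W_1\times W_2)$. The same sets work, with $\theta/2$, for solutions close to $u_0$. By (F3), finitely many pairs $(W_1,W_2)$ and a single $\theta>0$ serve all solutions.

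By [B, 6.1] there are $n_0\le n_1$ such that $\min_{n_0\le n\le n_1}B^n$ is uniformly within $\theta/10$ of $h$. For a Tonelli Lagrangian $L'$ and a class $c$, put
$$G_c=\min_{n_0\le n\le n_1}\big(A^n_{L'-c}+n\alpha\big),$$
where $\alpha$ is still the constant of $(L,c_0)$. Note that $|A^n_{L'-c}-A^n_{L-c}|\le n\sup|L'-L|$.

We can thus choose $\epsilon>0$ such that, whenever $\sup|L'-L|$, $|c-c_0|$ and $|c'-c_0|$ are less than $\epsilon$:

- $G_c$ and $G_{c'}$ are uniformly within $\theta/9$ of $h$;
- near each of the finitely many sets $\overline{W_1}$, the form $c-c'$ has a primitive $f$ with $|f|<\theta/9$.

Let $u$ be semiconcave. Take the pair $(W_1,W_2)$ belonging to the solution $u_0=\min_{x_0}(u(x_0)+h(x_0,\cdot))$, and define
$$v(x)=\min_{x_0\in M,\ y\in\overline{W_1},\ z\in\overline{W_2}}\big(u(x_0)+G_c(x_0,y)+f(y)+G_{c'}(y,z)+G_{c'}(z,x)\big).$$
The function $v$ is semiconcave, as a minimum of equi-semiconcave functions. After minimizing in $x_0$, the expression is within $4\theta/9<\theta/2$ of (7). So every minimizing configuration has $y\in W_1$ and $z\in W_2$.

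Such a configuration is realized by three minimizing arcs of $L'$. If an arc minimizing $L'-c$ has initial and final momenta $p_0$ and $p_1$, then $c-p_0$ and $p_1-c$ are superdifferentials of the action at its two endpoints [B, 1.4, 1.6]. At an interior minimum of a sum, superdifferentials of the summands add up to zero. Write $p^-$ and $p^+$ for the incoming and outgoing momenta at a junction. We obtain:

- At $x_0$, the only superdifferential of $u$ is $p_0-c$. So $u$ is differentiable there, and the first arc starts on $\mathcal G_{c,u}$.
- At $y$, we have $(p^--c)+(c-c')+(c'-p^+)=0$, so $p^-=p^+$.
- At $z$, likewise, $p^-=p^+$.

The three arcs therefore form one orbit, of integer duration at most $3n_1$. If $v$ is differentiable at $x$, its final momentum is $c'_x+dv_x$.

Let $E$ be the set of endpoints in $T^*M$ of all these orbits, for all $x$. It is compact, because speeds and durations are bounded and limits of minimizing configurations are minimizing. Hence
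$$\overline{\mathcal G_{c',v}}\subset E\subset\bigcup_{i=1}^{3n_1}\phi^i(\mathcal G_{c,u}).$$
So $c$ forces $c'$ for $L'$, for any $c,c'$ in the ball. ∎

### Proof of Theorem 3

Let $U\in\mathcal R^r$, and let $c_0$ be split by the cover $P$. By Theorem 1, Theorem 2 applies on $\hat M$ at $P^*c_0$. If $P^*c$ forces $P^*c'$, then $c$ forces $c'$ [B, 7.3]. So some ball around $c_0$ lies in one forcing class of $L+U'$, for all $U'$ sufficiently $C^0$-close to $U$. This proves item 1.

For item 2, take $U\in\mathcal U\cap\mathcal R^r$ and cover $\Gamma$ by finitely many such balls. Since $\Gamma$ is connected, it lies in one forcing class for all $U'$ in a $C^0$-open neighbourhood of $U$. The union of these neighbourhoods, intersected with $\mathcal U$, is the required set. ∎

## 7. The applications

It remains to check that the relevant classes are split. This needs only a $C^0$ estimate.

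**Lemma 12.** *Let $M_2$ be a closed Riemannian manifold and $o\in M_2$. Let $f,g\ge0$ be continuous functions on $M_2$, with $f>0$ off $o$ and $g(o)=0$. Given $C,\rho>0$, there is $\delta_0>0$ with the following property. If a $C^1$ curve $y:\mathbb R\to M_2$ satisfies*
$$\int_{t_1}^{t_2}\Big(\frac{|\dot y|^2}{C}+f(y)\Big)dt\le g(y(t_1))+g(y(t_2))+\frac{C}{t_2-t_1}+\delta_0(t_2-t_1)\tag{9}$$
*whenever $t_2-t_1\ge2$, then it stays within distance $\rho$ of $o$.*

*Proof.* Choose $e>0$ with $e\le\rho^2/(4C)$ and $f\ge e$ outside the ball $B(o,\rho/2)$. Let $\Omega=\{g<e/4\}$, and choose $f_0>0$ with $f\ge f_0$ outside $\Omega$. Take $T\ge2$ with $C/T<e/4$ and $Tf_0>2\max g+e$. Put $\delta_0=e/(16T)$.

By (9), the curve visits $\Omega$ in every interval of length $T$. Suppose that $\operatorname{dist}(y(t_0),o)>\rho$. On $[t_0,t_0+1]$ the curve either stays outside $B(o,\rho/2)$ or travels at least $\rho/2$. In both cases the integral over this interval is at least $e$.

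Choose visits to $\Omega$ at times $t_1\in[t_0-2T,t_0-T]$ and $t_2\in[t_0+T,t_0+2T]$. The right side of (9) is then less than $e$, a contradiction. ∎

We use this lemma as follows. Let $M=M_1\times M_2$ with $H_1(M_2,\mathbb Z)\neq0$, and fix $\rho$ less than the injectivity radius of $M_2$. *If all Aubry orbits of $c$ stay in $M_1\times\overline{B(o,\rho)}$ at all times, then $c$ is split.* Indeed, $M_2$ has a cover with $k\ge2$ sheets. In the induced cover of $M$, the Aubry set is the preimage of the Aubry set below [B, 7.1]. It is thus a disjoint union of $k$ nonempty compact invariant sets. By (F5), it is not a single static class.

### Proof of Corollary 4

Represent $c\in H^1(M_1,\mathbb R)$ by a form on $M_1$, and let $(q_1,q_2)$ be an Aubry orbit of $L+U$. On $[t_1,t_2]$, compare it with the following curve. The component $q_1$ is unchanged. The second component goes to $o$ along a shortest geodesic in unit time, rests there, and goes to $q_2(t_2)$ in the last unit of time.

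The terms $L_1-c$ cancel. Minimality gives (9) for $y=q_2$, provided $2\|U\|_{C^0}\le\delta_0$, with $C=2$ and
$$f(y)=\min_{t,q_1}V(t,q_1,y),\qquad g(y)=\tfrac12\operatorname{dist}(y,o)^2+\max\{V(t,q_1,y'):\operatorname{dist}(y',o)\le\operatorname{dist}(y,o)\}.$$
Take $\epsilon_0=\delta_0/2$. Then every class in $H^1(M_1,\mathbb R)$ is split for every $U\in\mathcal U$. Apply Theorem 3, taking $\Gamma$ to be a closed ball for the second assertion. ∎

### Proof of Corollary 5

Subtract a constant so that $\min\bar V=\bar V(o)=0$. Let $\delta_0$ be given by Lemma 12 for $M_2=\mathbb T$, $\rho=1/4$, $C=4Dd$, $f=\bar V$ and
$$g(y)=D\operatorname{dist}(y,o)^2+\max\{\bar V(y'):\operatorname{dist}(y',o)\le\operatorname{dist}(y,o)\}.$$
Put $\delta=\delta_0/6$. Choose a trigonometric polynomial $V_1$ with zero $(t,\theta)$-average and $\|V_0-\bar V-V_1\|_{C^0}<\delta$. Let $\mathcal K$ be its set of $(t,\theta)$-frequencies.

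For $c\in\Gamma$ put $\omega=\omega(c)$. The equation $\partial_tS+\omega\cdot\partial_qS=V_1$ has a trigonometric polynomial solution, bounded in $C^1$ uniformly on $\Gamma$. Let $L_0$ be the Legendre transform of $H_0$. The Lagrangian
$$\tilde L=L_0(v)-c\cdot v+H_0(c)+\mu V-\mu(\partial_tS+v\cdot\partial_qS)$$
has the same minimizers as $L_0+\mu V-c$.

The sum of the first three terms lies between $|v-\omega|^2/(2D)$ and $D|v-\omega|^2/2$. The remaining terms equal $\mu(V-V_1)-\mu(v-\omega)\cdot\partial_qS$, and
$$\mu|(v-\omega)\cdot\partial_qS|\le\frac{|v-\omega|^2}{4D}+D\mu^2|\partial_qS|^2.$$
Hence, for small $\mu$, all $c\in\Gamma$ and all $V$ with $\|V-V_0\|_{C^0}<\delta$,
$$\frac{|v-\omega|^2}{4D}+\mu(\bar V(y)-3\delta)\le\tilde L\le D|v-\omega|^2+\mu(\bar V(y)+3\delta).\tag{10}$$

Let $q(t)$ be an Aubry orbit. Put $\tau=\sqrt\mu\,t$ and $z(\tau)=q(t)-t\omega\in\mathbb T^d$. Since $\omega_d=0$, the last component of $z$ is $y$. On $[\tau_1,\tau_2]$, compare $z$ with the following curve. Its first $d-1$ components join their endpoints along a shortest geodesic at constant speed. Its last component goes to $o$ in unit time, rests, and returns in unit time.

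Use (10) and divide the actions by $\sqrt\mu$. Minimality gives (9) in the time $\tau$. So every $c\in\Gamma$ is split, and Theorem 3(2) applies with $U=\mu V$. ∎
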